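\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Gal}{{\rm Gal}}
\newenvironment{dem}{\noindent{\bf Proof:} }{\hfill$\Box$\medskip}

\title{On the determination of almost all primitive number fields by their regulators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study whether a number field can be recovered from its regulator. For totally real fields this is known, up to arithmetic equivalence, under the weak Schanuel conjecture. We prove it unconditionally for almost all primitive fields of any given signature, ordered by regulator. For the same set of fields, with few exceptions, we also exclude algebraic relations of bounded complexity among the regulators and linear relations of bounded complexity among the residues of the zeta functions.
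\end{abstract}

\section{Introduction}

The subject of this article is the following question: if two number fields have the same regulator, must they have the same Dedekind zeta function? In unit rank $1$ an equality of regulators is an equality of two algebraic numbers. In rank at least $2$, already for totally real cubic fields, it is a non-linear relation among logarithms of algebraic numbers, and Baker's theorem does not apply.

\medskip
\noindent The closest earlier results assume the weak Schanuel conjecture, that is, the algebraic independence of linearly independent logarithms of algebraic numbers. Under this assumption Cruz (see [5]) proves that the regulator of a totally real field determines its zeta function, and that regulators and residues attached to distinct zeta functions of such fields are linearly independent over $\Qb$. He also studies log-unit lattices. Under a special case of the same conjecture, Iizuka and Konomi (see [6]) obtain algebraic independence results for regulators of Galois fields. We know of no earlier unconditional result of this kind for almost all fields of a given signature of unit rank at least $2$.

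\medskip
\noindent We rely on two results: the solution of Wilkie's conjecture by Binyamini, Novikov and Zak (see [4]), in the form with blocks that goes back to Pila (see [9]), and Ax's functional version of Schanuel's conjecture (see [2]). Combining point counting with functional transcendence is the strategy of Pila and Zannier (cf.\ [11]), and points on a surface defined by a quadratic relation among logarithms were counted in [10]. What we add is the action of the Galois group. We show that a relation among logarithms survives any change of the logarithm outside a small set of isotypic components of $\Qb^{\times}\otimes\Q$. Rescaling one component at a time then recovers the permutation character of a field from its regulator.

\medskip
\noindent Recall that a field is primitive if its only proper subfield is $\Q$. In a given signature of degree $n\geq 3$ and unit rank $r$, there are at least $\exp(cT^{1/r})$ primitive fields with regulator at most $T$. Theorem \ref{teo:main} shows that all but $T^{\kappa}$ of them are determined by their regulator, up to arithmetic equivalence, among all fields of degree at most $n$. If the Galois group is $S_n$ they are determined up to isomorphism. In the last section we show that almost all of them are also determined among the primitive fields of all degrees.

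\medskip
\noindent We thus settle the density-one form of the question, for the ordering by regulator. The statement for every field remains open. For the ordering by discriminant we reach only the fields with large class number. Our independence statements concern coefficients of bounded degree and height, so they do not give the transcendence of any regulator.

\section{The setup}

We view number fields inside $\Qb\subset\mathbb{C}$ and count them up to isomorphism. We write $R_K$, $h_K$, $D_K$ and $\widetilde K$ for the regulator, class number, discriminant and Galois closure of $K$, with $R_K=1$ in unit rank $0$. For an \'etale algebra $A=\prod K_i$ we put $R_A=\prod R_{K_i}$. An $S_d$-field is a field of degree $d$ with $\Gal(\widetilde K/\Q)\cong S_d$. A real algebraic number is called {\it $T$-small} if its degree and its absolute logarithmic height are both at most $T$. Throughout, $T\geq 2$, so multiplicative constants can be absorbed into powers of $T$.

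\medskip
\noindent Let $V=\Qb^{\times}\otimes\Q$, and let $\ell:V\to\R$ be the $\Q$-linear map induced by $\alpha\mapsto\log|\alpha|$. Every vector of $V$ has a finite orbit under $G_\Q$, so
$$V=\bigoplus_\theta V_\theta ,$$
where $\theta$ runs over the irreducible rational representations of $G_\Q$ with open kernel. The projector $e_\theta$ onto $V_\theta$ commutes with $G_\Q$ and preserves every submodule. Hence it preserves $U_K=\mathcal{O}_K^\times\otimes\Q$, which is the space of $G_K$-invariants in the submodule spanned by all units. We put
$$r_\theta(K)=\dim_\Q e_\theta U_K .$$
Let $m_\theta(K)$ be the multiplicity of an irreducible complex constituent $\chi$ of $\theta$ in the permutation representation on the embeddings of $K$. It does not depend on $\chi$, since a permutation character is rational. We say that $\theta$ {\it occurs} in $K$ if $\theta\neq 1$ and $m_\theta(K)>0$. We extend $r_\theta$ and $m_\theta$ additively to \'etale algebras.

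\medskip
\noindent Let $\iota$ be complex conjugation. If $L/\Q$ is Galois with group $G$, the equivariant unit theorem says that $U_L\oplus\Q\cong\Q[G/\langle \iota\rangle]$ (cf.\ [14], Chapter I). Taking invariants we get $r_1(A)=0$ and
\begin{equation}\label{eq:rank}
r_\theta(A)=d_\theta\, m_\theta(A)\quad(\theta\neq1),\qquad d_\theta=\sum_{\chi}\frac{\chi(1)+\chi(\iota)}{2},
\end{equation}
where the sum is over the distinct complex constituents of $\theta$. We call $\theta$ {\it visible} if $\theta\neq 1$ and $\theta(\iota)\neq-1$. In that case $d_\theta>0$.

\medskip
\noindent Two fields are arithmetically equivalent if their permutation representations are isomorphic. This holds if and only if their zeta functions agree (see [8]). Such fields have the same product $h_KR_K$.\\
{\bf Remark:} A field $K'$ arithmetically equivalent to an $S_d$-field $K$ is isomorphic to $K$. Indeed, $K'$ corresponds to a subgroup of index $d$ in $S_d$. This subgroup has two orbits on the $d$ letters, because the permutation character has norm $2$. So it lies in some $S_a\times S_{d-a}$ with $0<a<d$, and comparing indices shows that it is the stabilizer of a letter.

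\section{The tools}

\subsection{Counting algebraic points}

A basic block is a connected regular ($C^1$) definable set contained in a connected regular semialgebraic set of the same dimension, called its semialgebraic closure. The following is Theorem 2 of [4] (arXiv numbering):

\begin{teo}\label{teo:BNZ}
Let $X\subset\R^m$ be a restricted sub-Pfaffian set. The points $x\in X$ with $[\Q(x):\Q]\leq g$ and multiplicative height at most $H$ are covered by ${\rm poly}(g,\log H)$ basic blocks contained in $X$. Their semialgebraic closures can be taken of bounded format and of degree ${\rm poly}(g,\log H)$. The polynomials depend only on the format and the degree of $X$.
\end{teo}

\noindent By a {\it cell} we mean a connected real-analytic semialgebraic submanifold of $\R_{>0}^m$. We write $\log x=(\log x_1,\dots,\log x_m)$.

\begin{cor}\label{teo:cells}
Given $m$ and $e$ there is a $\kappa$ with the following property. Let $F\in\R[x_1,\dots,x_m,z_1,\dots,z_m]$ have degree at most $e$. Then the solutions $x\in\R_{>0}^m$ of $F(x,\log x)=0$ with $T$-small coordinates are covered by at most $T^\kappa$ cells, on each of which $F(x,\log x)$ vanishes identically.
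\end{cor}

\begin{dem}
There are finitely many such solutions, so for large $M$ they lie in the projection $X$ of the set
$$\{(x,z):\ |z_i|\leq M,\ x_i=\exp(z_i),\ F(x,z)=0\}.$$
This is a restricted Pfaffian set. Its format and degree are bounded in terms of $m$ and $e$, independently of $M$ and of the coefficients of $F$ (cf.\ the proof of Corollary 1 in [4]). Apply theorem \ref{teo:BNZ} with $g=\lceil T\rceil^m$ and $H=\lceil \exp T\rceil$.

A block $B$ is open in its semialgebraic closure $S$, as both are manifolds of the same dimension. A cylindrical algebraic decomposition (see [3], Chapters 5 and 11) divides $S\cap\R_{>0}^m$ into $T^{O(1)}$ cells. If one of these cells meets $B$, the analytic function $F(x,\log x)$ vanishes on a non-empty open subset of it, and so on all of it.
\end{dem}

\subsection{Logarithms of algebraic functions}

We use the following case of Theorem 3 of [2]:

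\begin{teo}\label{teo:Ax}
Let $f_1,\dots,f_s$ be analytic functions on a connected real-analytic manifold, linearly independent over $\Q$ modulo constants. Let $\rho$ be the generic rank of their Jacobian matrix. Then the field generated over $\R$ by the $f_i$ and the $\exp(f_i)$ has transcendence degree at least $s+\rho$.
\end{teo}

\noindent For a cell $C$, let $N_C$ be the space of $a\in\Q^m$ such that $a\cdot\log x$ is constant on $C$. Let $W_C\subset\R^m$ be the orthogonal complement of $N_C$.

\begin{lema}\label{teo:translate}
If a polynomial $F$ satisfies $F(x,\log x)=0$ on $C$, then $F(x,\log x+w)=0$ for all $x\in C$ and $w\in W_C$.
\end{lema}

\begin{dem}
Renumber the coordinates so that the first $s$ standard vectors give a basis of $\Q^m/N_C$. The functions $f_i=\log x_i$, $i\leq s$, are then linearly independent over $\Q$ modulo constants on $C$. Moreover $\log x=L(f_1,\dots,f_s)$, where $L$ is an affine bijection from $\R^s$ onto a translate of $W_C$. In particular all the functions $x_i$ on $C$ are algebraic over $\R(x_1,\dots,x_s)$.

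The transcendence degree of the latter field is the dimension of the semialgebraic image of $C$ under $(x_1,\dots,x_s)$, and this dimension is $\rho$. By theorem \ref{teo:Ax} the $f_i$ are therefore algebraically independent over $\R(x_1,\dots,x_m)$. So all the coefficients of $F(x,L(u))$, as a polynomial in $u$, vanish on $C$.
\end{dem}

\subsection{Small units}

Let $K$ have degree at most $n$ and unit rank $r\geq 1$. For each of the $r+1$ infinite places $v$ choose $\sigma_v\in G_\Q$ inducing it, and let $n_v\in\{1,2\}$ be its local degree. The log-unit lattice
$$\Lambda_K=\{(n_v\log|\sigma_v\varepsilon|)_v:\ \varepsilon\in\mathcal{O}_K^\times\}\subset\R^{r+1}$$
has covolume $\sqrt{r+1}\,R_K$. Its non-zero vectors have length $\gg_n1$, because there are finitely many algebraic integers of degree at most $n$ with all conjugates bounded. In particular $R_K\gg_n 1$.

By Hermite's inequality $\Lambda_K$ has a basis whose lengths have product at most $2^{r^2}$ times the covolume. We call such a basis {\it reduced}. This notion is invariant under similarities, and every vector of a reduced basis has length $\ll_n R_K$. Let $\varepsilon_1,\dots,\varepsilon_r$ be the corresponding units, and put
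\begin{equation}\label{eq:x}
x_{vj}=|\sigma_v\varepsilon_j|^{n_v}.
\end{equation}
These are positive algebraic units of degree at most $n^2$ and height $\ll_nR_K$. In $V$, written additively, $x_{vj}=\frac{n_v}{2}(1+\iota)\sigma_v\varepsilon_j$.

Omitting one place, and inverting $\varepsilon_1$ if necessary, we have
$$R_K=\det(\log x_{vj}).$$
The same formula holds for an \'etale algebra $A$ of degree at most $n$: we arrange the matrices of its factors in diagonal blocks and put $x_{vj}=1$ elsewhere. Each factor has regulator $\ll_n R_A$, so if $R_A\leq T$ all the $x_{vj}$ are $O_n(T)$-small. In rank $0$ the determinant is empty and equal to $1$.

\section{Study of the relations}

\subsection{Changing the logarithm}

\begin{prop}\label{teo:change}
Given $m$ and $e$ there is a $\kappa$ with the following property. For every $F\in\R[x_1,\dots,x_m,z_1,\dots,z_m]$ of degree at most $e$ and every $T$, there is a set $\E$ of at most $T^\kappa$ representations $\theta$ such that
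$$F(x,\log x)=0\quad\Longrightarrow\quad F\bigl(x,\lambda(x_1),\dots,\lambda(x_m)\bigr)=0$$
for every $x\in\R_{>0}^m$ with $T$-small coordinates and every $\Q$-linear map $\lambda:V\to\R$ that agrees with $\ell$ on $\bigoplus_{\theta\in\E}V_\theta$.
\end{prop}

\begin{dem}
In each cell $C$ of corollary \ref{teo:cells} that contains a point with $T$-small coordinates, choose one such point $y_C$. Its coordinates generate a $G_\Q$-submodule of $V$ of dimension at most $mT$. Let $\E$ consist of the irreducible constituents of all these submodules. It has $T^{O(1)}$ elements.

Let $x$ be a solution with $T$-small coordinates, lying in the cell $C$, and let $a\in N_C\cap\Z^m$. The monomial $x^a=\prod x_i^{a_i}$ equals $y_C^a$, so its class lies in $\bigoplus_{\theta\in\E}V_\theta$. Hence $\lambda(x^a)=\ell(x^a)$. This says that the vector $w=(\lambda(x_i)-\log x_i)_i$ is orthogonal to $N_C$. Now apply lemma \ref{teo:translate}.
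\end{dem}

\subsection{Rescaling a regulator}

Given real numbers $t_\theta$, let $\lambda_t:V\to\R$ be the map equal to $t_\theta\ell$ on $V_\theta$. For the numbers (\ref{eq:x}) attached to an \'etale algebra $A$ we have
\begin{equation}\label{eq:scale}
\det\bigl(\lambda_t(x_{vj})\bigr)=R_A\prod_\theta t_\theta^{\,r_\theta(A)} .
\end{equation}
It is enough to check this for a field $K$. The map $\mathcal{L}:U_K\otimes\R\to\R^r$ given by $u\mapsto(n_v\ell(\sigma_vu))_v$ has determinant $R_K$ in the basis $\varepsilon_j$. As $e_\theta$ commutes with $\iota$ and $\sigma_v$, the matrix $(\lambda_t(x_{vj}))$ is that of $\mathcal{L}\circ\sum t_\theta e_\theta$. Finally, $\sum t_\theta e_\theta$ has determinant $\prod t_\theta^{r_\theta(K)}$ on $U_K\otimes\R$.\\
{\bf Remark:} This is a form of the classical factorization of regulators along characters (cf.\ [14]).

\subsection{Linear relations among regulators}

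\begin{prop}\label{teo:linear}
Given $n$ and $k$ there is a $\kappa$ with the following property. For all real $\gamma_1,\dots,\gamma_k$ and every $T$, there is a set $\E$ of at most $T^\kappa$ representations such that the following holds. Let $A_1,\dots,A_k$ be \'etale algebras of degree at most $n$ and regulator at most $T$, let $b_1,\dots,b_k$ be $T$-small, and suppose that
$$\sum_{i=1}^k\gamma_ib_iR_{A_i}=0 .$$
Write $i\sim j$ if $m_\theta(A_i)=m_\theta(A_j)$ for every visible $\theta\notin\E$. Then the sum over each class of $\sim$ vanishes separately.
\end{prop}

\begin{dem}
There are boundedly many possibilities for the unit ranks of the $A_i$ and the signs $s_i\in\{0,\pm1\}$ of the $b_i$. So we may fix them, and take the union of the resulting sets $\E$. Put $y_i=|b_i|$ if $b_i\neq0$ and $y_i=1$ otherwise. With the numbers $x^{(i)}_{vj}$ of section 3.3, the relation reads
$$\sum_i\gamma_is_iy_i\det\bigl(\log x^{(i)}_{vj}\bigr)=0 .$$
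This is a polynomial equation of bounded degree in a bounded number of positive $O_n(T)$-small numbers and their logarithms. Let $\E$ be given by proposition \ref{teo:change}. We may then use $\lambda_t$ with $t_\theta=1$ for $\theta\in\E$ and the other $t_\theta$ arbitrary. By (\ref{eq:scale}),
$$\sum_i\gamma_ib_iR_{A_i}\prod_{\theta\notin\E}t_\theta^{\,r_\theta(A_i)}=0$$
identically in the $t_\theta$. By (\ref{eq:rank}), the monomials attached to $i$ and $j$ are equal exactly when $i\sim j$.
\end{dem}

\subsection{Primitive fields}

Let $K$ be primitive of degree at least $3$, and let $G=\Gal(\widetilde K/\Q)$. Then $G$ is a primitive permutation group, so each of its non-trivial normal subgroups is transitive. Let $\theta$ occur in $K$.

\medskip
\noindent $\bullet$ $\theta$ is faithful on $G$. Otherwise its kernel would be transitive, and would fix only the constants in the permutation representation.\\
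$\bullet$ $\theta$ is visible. Otherwise, by faithfulness, $\iota$ would generate a normal subgroup of order $2$, which cannot be transitive.

\medskip
\noindent In particular $\theta$ determines $\widetilde K$, so it occurs in $O_n(1)$ primitive fields of degree at most $n$. Given a set $\E$, we call a primitive field of degree between $3$ and $n$ {\it exceptional} if some $\theta\in\E$ occurs in it. There are $O_n(\#\E)$ exceptional fields. In sections 4.5 to 4.7, the letters $K$ and $K_i$ denote primitive fields of degree between $3$ and $n$ with regulator at most $T$.

\subsection{Equal regulators}

Apply proposition \ref{teo:linear} with $k=2$ and $(\gamma_1,\gamma_2)=(1,-1)$. Suppose that $K$ is not exceptional, and that $K'$ is any field of degree at most $n$ with $R_{K'}=R_K$. Neither term of the relation $R_K-R_{K'}=0$ vanishes, so the two lie in the same class. Thus
\begin{equation}\label{eq:contain}
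m_\theta(K')=m_\theta(K)\quad\mbox{for every $\theta$ occurring in $K$.}
\end{equation}
The permutation representation of $K'$ therefore contains that of $K$. If $[K':\Q]\leq[K:\Q]$, the two fields are arithmetically equivalent.

\medskip
\noindent Next let $0<\tau\leq T$, and take $(\gamma_1,\gamma_2)=(1,-\tau)$ and $A_2=\Q$. If $R_K=\tau$, then $K$ and $\Q$ lie in the same class, so $K$ is exceptional for this choice of the $\gamma_i$. As $\kappa$ does not depend on the $\gamma_i$, we obtain
\begin{equation}\label{eq:mult}
\#\{K:\ R_K=\tau\}\leq T^{O_n(1)},\quad\mbox{uniformly in }\tau\leq T .
\end{equation}

\subsection{Residues and polynomial relations}

Suppose that $K_1,\dots,K_k$ are not exceptional and are pairwise arithmetically inequivalent. For $i\neq j$ there is a $\theta\neq1$ with $m_\theta(K_i)\neq m_\theta(K_j)$. It occurs in one of the two fields, so it is visible and not in $\E$. All the classes in proposition \ref{teo:linear} are then singletons. Taking $\gamma_i=1$, we see that the $R_{K_i}$ satisfy no non-trivial linear relation with $T$-small coefficients.

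\medskip
\noindent The same holds for the residues
$${\rm res}_{s=1}\zeta_K=\pi^{r_2}\cdot\frac{2^{r_1+r_2}h_K}{w_K\sqrt{|D_K|}}\cdot R_K ,$$
where $(r_1,r_2)$ is the signature and $w_K$ the number of roots of unity. Indeed, the unit $\varepsilon_1$ generates the primitive field $K$, so $\log|D_K|\ll_nT$. Landau's bound (cf.\ [7])
\begin{equation}\label{eq:Landau}
h_KR_K\ll_n|D_K|^{1/2}(\log|D_K|)^{n-1}
\end{equation}
then gives $\log h_K\ll_nT$. The middle factor is thus of degree at most $2$ and height $O_n(T)$, and we absorb it into $b_i$. We apply proposition \ref{teo:linear} with $O_n(T)$ in place of $T$, for each of the boundedly many choices of the $\gamma_i$ among the powers $\pi^{r_2}$.

\medskip
\noindent Finally, a monomial $\prod R_{K_i}^{a_i}$ of degree at most $e$ is the regulator of the \'etale algebra $A_a=\Q\times\prod K_i^{a_i}$. This algebra has degree at most $ne+1$ and regulator at most $T^e$. So a polynomial relation is a linear relation among the $R_{A_a}$, and we take the set $\E$ that proposition \ref{teo:linear} provides for it. Suppose that the $K_i$ are not exceptional and that the $\widetilde K_i$ are distinct. Choose $\theta_i$ occurring in $K_i$. By faithfulness it occurs in no other $K_j$, so
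$$m_{\theta_i}(A_a)=a_i\,m_{\theta_i}(K_i).$$
Again the classes are singletons, and all the coefficients of the relation vanish.

\subsection{Similar log-unit lattices}

Let $K$ be an $S_d$-field of unit rank $r\geq2$. Let $K'$ be a field of degree at most $d$ with $R_{K'}\leq T$, and suppose that $\Lambda_K$ and $\Lambda_{K'}$ are similar. Choose a reduced basis of $\Lambda_K$ and carry it by the similarity to a reduced basis of $\Lambda_{K'}$. Let $Z=(\log x_{vj})$ and $Z'=(\log x'_{vj})$ be the resulting $(r+1)\times r$ matrices, with no place omitted. The Gram matrices $P=Z^{\rm t}Z$ and $P'=Z'^{\,\rm t}Z'$ are proportional, that is,
\begin{equation}\label{eq:Gram}
\sum_{i,j,p,q}(P_{ij}P'_{pq}-P_{pq}P'_{ij})^2=0 .
\end{equation}
Take the set $\E$ given by proposition \ref{teo:change} for this equation, and assume that $K$ is not exceptional. The only $\theta$ occurring in $K$ is the standard representation of $S_d$. So $U_K\subset V_\theta$ and $\theta\notin\E$.

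\medskip
\noindent The submodule $M_j$ generated by $\varepsilon_j$ is a non-zero quotient of the permutation representation and lies in $V_\theta$, so $M_j\cong\theta$. Write $\sum M_j\cong\theta^s$. Its space of $G_K$-invariants has dimension $s$ and contains $\varepsilon_1,\dots,\varepsilon_r$. Hence $s=r$ and the sum is direct. We can therefore choose $\lambda$ equal to $0$ on $M_2,\dots,M_r$, and equal to $\ell$ on $M_1$ and on every $V_{\theta'}$ with $\theta'\neq\theta$.

\medskip
\noindent Suppose that $\theta$ does not occur in $K'$. Then passing from $\ell$ to $\lambda$ leaves $P'$ unchanged, of rank $r\geq 2$, and turns $P$ into a matrix of rank $1$. These are not proportional, although (\ref{eq:Gram}) must still hold. So $\theta$ occurs in $K'$. Comparing degrees shows that $K'$ is arithmetically equivalent to $K$, and hence isomorphic to it.

\subsection{Conclusion}

We take the union of the boundedly many sets $\E$ used for (\ref{eq:contain}) and in sections 4.6 and 4.7. What we have proved is the following:

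\begin{teo}\label{teo:main}
Let $n\geq3$ and $k,e\geq1$. There is a $\kappa=\kappa(n,k,e)$ such that, for every $T\geq2$, there is a set of at most $T^\kappa$ number fields with the following property. Let $K,K_1,\dots,K_k$ be primitive fields outside this set, of degree between $3$ and $n$ and of regulator at most $T$. Then:
\begin{enumerate}
\item[{\rm (i)}] Every number field $K'$ with $[K':\Q]\leq[K:\Q]$ and $R_{K'}=R_K$ has $\zeta_{K'}=\zeta_K$. If $K$ is an $S_d$-field, then $K'\cong K$.
\item[{\rm (ii)}] If the $\zeta_{K_i}$ are distinct, then neither the regulators $R_{K_i}$ nor the residues ${\rm res}_{s=1}\zeta_{K_i}$ satisfy a non-trivial linear relation with $T$-small coefficients.
\item[{\rm (iii)}] If the $\widetilde K_i$ are distinct, then no non-zero polynomial of degree at most $e$ with $T$-small coefficients vanishes at $(R_{K_1},\dots,R_{K_k})$.
\item[{\rm (iv)}] If $K$ is an $S_d$-field of unit rank at least $2$, then every field $K'$ of degree at most $d$ with $R_{K'}\leq T$ and $\Lambda_{K'}$ similar to $\Lambda_K$ is isomorphic to $K$.
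\end{enumerate}
\end{teo}
{\bf Remark:} Proposition \ref{teo:linear} applies to all number fields. Primitivity is needed only to pass from a few representations to a few fields.

\section{Examples}

To see that $T^\kappa$ exceptions are few, we need many fields with small regulator. We use a variant of the families of Ankeny, Brauer and Chowla (see [1]). Fix a signature $(r_1,r_2)$ of degree $n=r_1+2r_2\geq3$, and put $r=r_1+r_2-1$.

\medskip
\noindent Choose monic polynomials $F_0,\dots,F_r\in\Z[w]$, of which $r_1$ are linear and $r_2$ are quadratic with negative discriminant. Put $d_i=\deg F_i$. We require that $F=\prod F_i$ have simple roots and $n-1$ distinct critical values. This is a non-empty Zariski open condition on the coefficients of the $F_i$, and the admissible integer coefficients are Zariski dense, so such a choice exists. For a positive integer $t$ let
$$f_t(X)=t^nF(X/t)+1\in\Z[X].$$
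For totally real cubic fields one can take $F=w^3-w$, so that $f_t=X^3-t^2X+1$.

\medskip
\noindent The Galois group of $F(w)-s$ over $\Qb(s)$ is transitive. It is generated by the inertia groups above the critical values, each of which is generated by a transposition. So it is $S_n$. The critical values are non-zero, so the substitution $s=-t^{-n}$ is unramified above them, and the group over $\Qb(t)$ is still $S_n$. By Hilbert's irreducibility theorem (see [13], Chapter 3), for a set of $t$ of density $1$ a root $\alpha$ of $f_t$ generates an $S_n$-field $K_t$.

\medskip
\noindent As $t\to\infty$ the conjugates of $\alpha/t$ tend to the roots of $F$. So for large $t$ the field $K_t$ has signature $(r_1,r_2)$, and its infinite places $v=0,\dots,r$ correspond to the factors $F_v$. The algebraic integers $\eta_i=t^{d_i}F_i(\alpha/t)$ have product $-1$, so they are units. They satisfy
$$\log|\sigma_v\eta_i|=(d_i-n\delta_{vi})\log t+O(1).$$
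This is clear for $i\neq v$, and the case $i=v$ follows from $\prod\eta_i=-1$. The matrix $(d_i-n\delta_{vi})_{1\leq v,i\leq r}$ has determinant $\pm\, d_0n^{r-1}\neq0$. Hence $\eta_1,\dots,\eta_r$ are independent for large $t$, and
\begin{equation}\label{eq:family}
R_{K_t}\ll(\log t)^r,\qquad |D_{K_t}|\leq|{\rm disc}\,f_t|\ll t^{n(n-1)} .
\end{equation}

\noindent It remains to count repetitions. Let $t\leq Y$. The unit $\eta_0^{d_1}/\eta_1^{d_0}$ has height $O(\log Y)$, and it is the value at $\alpha/t$ of the non-constant rational function $F_0^{d_1}/F_1^{d_0}$. It determines $\alpha/t$ up to four possibilities, and $\alpha/t$ determines $t$ through $F(\alpha/t)=-t^{-n}$. By the lower bound for lattice vectors in section 3.3, a field of our signature has $O((\log Y)^r)$ units of height $O(\log Y)$. So the $K_t$ with $t\leq Y$ include $\gg Y/(\log Y)^r$ distinct $S_n$-fields.

\medskip
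\noindent Take $\log Y$ to be a small multiple of $T^{1/r}$. We find a $c>0$ such that, for large $T$,
\begin{equation}\label{eq:many}
\#\{S_n\mbox{-fields of signature }(r_1,r_2)\mbox{ with }R_K\leq T\}\geq\exp(cT^{1/r}).
\end{equation}
The primitive fields of this signature with $R_K\leq T$ are finite in number, since $\log|D_K|\ll_n T$ (see section 4.6). We conclude:

\begin{cor}\label{teo:density}
Order by regulator either the primitive fields or the $S_n$-fields of a given signature of degree $n\geq3$. The proportion of those with $R_K\leq T$ that are excluded in theorem \ref{teo:main} is $O(T^\kappa\exp(-cT^{1/r}))$. In particular, almost every non-cyclic totally real cubic field is the only cubic field with its regulator.
\end{cor}

\subsection{Fields with large class number}

Let $\kappa=\kappa(n,1,1)$ and $\delta=1/(2\kappa n^2)$. Consider the $S_n$-fields of signature $(r_1,r_2)$ with $|D_K|\leq X$ and $h_K\geq|D_K|^{1/2-\delta}$. By (\ref{eq:Landau}) they have $R_K\leq X^{2\delta}$ for large $X$. So at most $X^{1/n^2}$ of them fail part (i) of theorem \ref{teo:main}.

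\medskip
\noindent On the other hand, take the fields $K_t$ with $t\leq Y$, where $Y$ is a small multiple of $X^{1/(n(n-1))}$. The number of fields of degree $n$ with $|D_K|\leq B$ is $B^{O_n(1)}$ (see [12]). So all but $(\log Y)^{O(1)}$ of the $K_t$ have $|D_K|\geq(\log Y)^{4r/\delta}$. For these, (\ref{eq:family}) and the Brauer--Siegel bound $h_KR_K\gg|D_K|^{1/2-\delta/2}$ in fixed degree (cf.\ [7]) give $h_K\geq|D_K|^{1/2-\delta}$ once $Y$ is large. This produces $X^{1/(n(n-1))-o(1)}$ fields, and therefore:

\begin{cor}
For each $n\geq3$ there is a $\delta>0$ with the following property. Order by absolute discriminant the $S_n$-fields of a given signature with $h_K\geq|D_K|^{1/2-\delta}$. Then almost every one of them is the only field of degree at most $n$ with its regulator.
\end{cor}

\section{Improving theorem \ref{teo:main}}

The exponent $\kappa$ depends on the degree, so theorem \ref{teo:main} compares $K$ only with fields of bounded degree. We now remove this restriction for primitive fields $K'$. We keep the signature of section 5, and $K$ runs over its primitive fields with $R_K\leq T$. Fields $K'$ of degree at most $2$ are already covered.

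\subsection{Fields of unit rank at most $r$}

Such a field $K'$ has degree at most $2r+2$, and so does $K$. Apply section 4.5 with this bound for the degree. For all but $T^{O(1)}$ fields $K$, the equality $R_{K'}=R_K$ implies (\ref{eq:contain}). By (\ref{eq:rank}), the representations occurring in $K$ then contribute $r$ to the unit rank of $K'$, so no other visible representation occurs in $K'$. If $K'$ is primitive of degree at least $3$, every representation occurring in it is visible. Hence $K'$ and $K$ are arithmetically equivalent.

\subsection{Fields of larger unit rank}

Let $K'$ be primitive, of degree $n'$ and unit rank $r'>r$, with $R_{K'}\leq T$. By Zimmert's theorem (see [15]) there are absolute constants $c_0>0$ and $c_1>1$ with $R_{K'}\geq c_0c_1^{n'}$. So $n'\ll\log T$.

\medskip
\noindent Minkowski's theorem gives a non-torsion unit $\varepsilon$ with $|n_v\log|\sigma_v\varepsilon||\leq T^{1/r'}$ at $r'$ of the infinite places. By the product formula its Mahler measure is at most $\exp(r'T^{1/r'})$. The coefficients of its minimal polynomial are then at most $2^{n'}\exp(n'T^{1/(r+1)})$ in absolute value, and $\varepsilon$ generates $K'$. Counting these polynomials and summing over $n'$, we see that there are at most
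$$\exp\bigl(O(T^{1/(r+1)}\log^2T)\bigr)$$
such fields $K'$. By (\ref{eq:mult}), each of them shares its regulator with at most $T^{O(1)}$ fields $K$. The total is negligible compared with (\ref{eq:many}). Together with corollary \ref{teo:density}, this proves:

\begin{teo}\label{teo:final}
Order by regulator either the primitive fields or the $S_n$-fields of a given signature of degree $n\geq3$. A set of density $1$ of these fields $K$ has the following property. If $K'$ is a primitive number field of any degree, or any number field of degree at most $n$, and $R_{K'}=R_K$, then $\zeta_{K'}=\zeta_K$. In the case of $S_n$-fields, $K'\cong K$.
\end{teo}

\section{Bibliography}

\noindent [1] {\it N. C. Ankeny, R. Brauer, S. Chowla}, A note on the class-numbers of algebraic number fields, Amer. J. Math. {\bf 78} (1956) 51--61

\noindent [2] {\it J. Ax}, On Schanuel's conjectures, Ann. of Math. {\bf 93} (1971) 252--268

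\noindent [3] {\it S. Basu, R. Pollack, M.-F. Roy}, Algorithms in Real Algebraic Geometry, 2nd edition, (2006) Springer-Verlag

\noindent [4] {\it G. Binyamini, D. Novikov, B. Zak}, Wilkie's conjecture for Pfaffian structures, Ann. of Math. {\bf 199} (2024) 795--821; arXiv:2202.05305

\noindent [5] {\it J. Cruz}, Classification of totally real number fields via their zeta function, regulator, and log unit lattice, preprint (2025), arXiv:2512.03432

\noindent [6] {\it Y. Iizuka, Y. Konomi}, Algebraic independence of regulators of number fields Galois over the rational number field under the weak Schanuel conjecture, preprint (2026), arXiv:2611.41051

\noindent [7] {\it W. Narkiewicz}, Elementary and Analytic Theory of Algebraic Numbers, 3rd edition, (2004) Springer-Verlag

\noindent [8] {\it R. Perlis}, On the equation $\zeta_K(s)=\zeta_{K'}(s)$, J. Number Theory {\bf 9} (1977) 342--360

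\noindent [9] {\it J. Pila}, On the algebraic points of a definable set, Selecta Math. {\bf 15} (2009) 151--170

\noindent [10] {\it J. Pila}, Counting rational points on a certain exponential-algebraic surface, Ann. Inst. Fourier {\bf 60} (2010) 489--514

\noindent [11] {\it J. Pila, U. Zannier}, Rational points in periodic analytic sets and the Manin--Mumford conjecture, Rend. Lincei Mat. Appl. {\bf 19} (2008) 149--162

\noindent [12] {\it W. M. Schmidt}, Number fields of given degree and bounded discriminant, Ast\'erisque {\bf 228} (1995) 189--195

\noindent [13] {\it J-P. Serre}, Topics in Galois Theory, (1992) Jones and Bartlett

\noindent [14] {\it J. Tate}, Les conjectures de Stark sur les fonctions $L$ d'Artin en $s=0$, (1984) Birkh\"auser

\noindent [15] {\it R. Zimmert}, Ideale kleiner Norm in Idealklassen und eine Regulatorabsch\"atzung, Invent. Math. {\bf 62} (1981) 367--380

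\end{document}
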